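# LOCAL LIFTING OF ISOMORPHISMS BETWEEN STABLE CORONA ALGEBRAS AND BROWN–DOUGLAS–FILLMORE TYPE THEOREMS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study, in ZFC, an arbitrary isomorphism $\Phi$ between the corona algebras of two separable stable $C^*$-algebras $A$ and $B$.

If $A$ absorbs the Cuntz algebra $\mathcal O_\infty$ tensorially, then, after one inner perturbation, $\Phi$ is induced on each separable subalgebra by an isomorphism of $A$ onto $B$. No exactness or simplicity is assumed. This answers Sakai's question on corona algebras for the class of $\mathcal O_\infty$-stable algebras.

For general $A$ and $B$ we prove that $\Phi$ preserves the existence of completely positive liftings and induces a $KK$-equivalence. It follows that the automorphisms of the Calkin algebra act trivially on the $K$-homology of every separable $C^*$-algebra, nuclear or not.

## Introduction

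The *corona algebra* of a non-unital $C^*$-algebra $A$ is the quotient
$$Q(A)=M(A)/A$$
of its multiplier algebra. For the algebra $\mathcal K$ of compact operators on $\ell^2$ this is the Calkin algebra. An isomorphism $\alpha:A\to B$ extends to the multipliers and induces an isomorphism $\bar\alpha:Q(A)\to Q(B)$. We call *trivial* the isomorphisms $\operatorname{Ad}u\circ\bar\alpha$ with $u\in Q(B)$ unitary. An isomorphism is *locally trivial* if on each separable subalgebra it agrees with a trivial one.

Triviality depends on set theory. The Calkin algebra has outer automorphisms under the Continuum Hypothesis [P-W] and has none under the Open Colouring Axiom [F 1]. The first result extends to all coronas of separable stable algebras [Co-F]. For the rigidity obtained from forcing axioms see [F-G-V-V] and [A-F-T]. These results leave two questions open in ZFC.

The first, attributed to Sakai in [E], asks whether separable simple non-unital $C^*$-algebras with isomorphic coronas are isomorphic (see [F-G-V-V], Question 4.19). Elliott [E] answered it for matroid algebras. Farah and Szabó [F-S], continuing [F 2], answered it for stabilizations of strongly self-absorbing algebras.

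The second asks whether every isomorphism is at least locally trivial, as all known automorphisms of the Calkin algebra are. It contains the questions of Brown, Douglas and Fillmore [B-D-F], whether automorphisms of the Calkin algebra preserve the Fredholm index and act trivially on $\operatorname{Ext}(X)$ for compact metrizable $X$. Both were recently answered affirmatively in [Ind], the latter by using the nuclearity of $C(X)$.

We settle the two questions for all separable stable algebras which are $\mathcal O_\infty$-stable, that is, satisfy $A\cong A\otimes\mathcal O_\infty$: every isomorphism between their coronas is locally trivial (Theorem 4). By [Co-F], the word "locally" cannot be omitted.

Without $\mathcal O_\infty$-stability we still show that isomorphisms of stable coronas preserve semisplit extensions and induce $KK$-equivalences (Theorem 2). This extends the result of [Ind] on $\operatorname{Ext}(X)$ to the $K$-homology of all separable $C^*$-algebras. It also shows that an automorphism of the Calkin algebra is inner on every separable subalgebra having a completely positive lifting (Theorem 3). For the remaining subalgebras of the Calkin algebra we do not decide the question.

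Our configuration resembles one used by D'Antoni and Zsidó ([D-Z], Lemma 4 and Theorem 3). They place a "flat" projection $\frac1d\sum v_iv_j^*$ in each of a sequence of orthogonal corners and average over a unitary group, in order to test strict approximation in all corners at once. We use projections of the same form, associated with a Kazhdan group. Compression by them then becomes multiplicative on a relative commutant in the corona (Lemma 3). This fact is due to [F 2] and [F-S] and goes back to [W]; property (T) is exploited in related ways in [M-T] and [Ind].

The new steps are the following. A summable perturbation of Weyl–von Neumann type makes $\Phi$ fix the configuration (Lemma 2). The compression then turns $\Phi$ into a non-degenerate asymptotic lifting (Theorem 1). Finally, such liftings are unique in a sense strong enough to force their convergence (Lemmas 5 and 6).

## 1 Asymptotic Liftings of Corona Isomorphisms

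From now on $A$ and $B$ are non-zero, separable and stable, $\Phi:Q(A)\to Q(B)$ is a $*$-isomorphism, and $q$ denotes the quotient maps. By stability we regard the algebra $\mathcal L(\ell^2)$ of bounded operators as a unital subalgebra of both $M(A)$ and $M(B)$, in such a way that bounded $s^*$-convergent sequences converge strictly. Recall that $K_1(M(B))=0$ ([Bl], 12.2.1).

Fix isometries $s_l\in\mathcal L(\ell^2)$ with $\sum_{l\ge1}s_ls_l^*=1$, and put
$$\pi(x)=\sum_l s_lxs_l^*,\qquad S=\sum_l s_{l+1}s_l^*,\qquad P_g=\sum_{l\le g}s_ls_l^*=1-S^gS^{*g},$$
$$t_1=\sum_l s_{2l-1}s_l^*,\qquad t_2=\sum_l s_{2l}s_l^*.$$
The isometries $S,t_1,t_2$ commute with the range of $\pi$, and $t_1,t_2$ generate a unital copy of $\mathcal O_2$. For $a$ in $A$ or in $B$ we have $\|aS^g\|\to0$ as $g\to\infty$.

Two facts about a unital $C^*$-algebra $D$ will be used.

**(K1)** ([Cu]; see [R], 4.1.) Full, properly infinite projections of $D$ with the same $K_0$-class are equivalent. If $p$ is such a projection, every class in $K_1(D)$ is represented by $c+(1-p)$ with $c$ unitary in $pDp$.

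**(K2)** ([B-R-R], Lemma 2.4.) Let $u\in D$ be a unitary with trivial $K_1$-class. If $u$ commutes with a projection $p$ such that $1\precsim p$ and $1\precsim 1-p$, then $u$ is homotopic to $1$ in the unitary group of $D$.

The first lemma is the usual Pełczyński decomposition argument.

**Lemma 1.** *Let $\varphi,\psi:E\to D$ be unital $*$-homomorphisms, each of which commutes with some unital copy of $\mathcal O_2$ in $D$. If there are isometries $v,w\in D$ with*
$$\psi(x)v=v\varphi(x),\qquad \varphi(x)w=w\psi(x),\qquad x\in E,$$
*then $\varphi$ and $\psi$ are unitarily equivalent.*

**Proof.** Work in the commutant of $(\varphi\oplus\psi)(E)$ in $M_2(D)$, with $e=1\oplus0$ and $f=0\oplus1$. We have $e\sim e\oplus e$ and $f\sim e\oplus r$ for some $r$. Hence $f\sim e\oplus e\oplus r\sim e\oplus f$. Symmetrically $e\sim e\oplus f$, so $e\sim f$. $\square$

Let $\Gamma=SL_3(\mathbb Z)$. This group has property (T), and it has a sequence of mutually inequivalent irreducible representations $\sigma_n:\Gamma\to U(d_n)$. Choose isometries $w_{ni}\in\mathcal L(\ell^2)$, $n\geq1$, $1\le i\le d_n$, with $\sum w_{ni}w_{ni}^*=1$. We identify
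$$N=\prod_nM_{d_n}(\mathbb C)$$
with the von Neumann subalgebra of $\mathcal L(\ell^2)$ having the matrix units $w_{ni}w_{nj}^*$. Put $z_n=\sum_iw_{ni}w_{ni}^*$ and $\sigma(\gamma)=(\sigma_n(\gamma))_n\in N$. For a bounded sequence $x=(x_n)$ of multipliers let
$$\nu(x)=\sum_{n,i}w_{ni}x_nw_{ni}^*.$$
Then $\nu$ is a unital $*$-homomorphism whose range commutes with $N$.

**Lemma 2.** *For every separable unital $C^*$-subalgebra $C\subset N$ there is a unitary $u\in Q(B)$ such that $\Phi(q(a))=uq(a)u^*$ for all $a\in C$.*

**Proof.** The constant sequences $t_1,t_2$ give, through $\nu$, a copy of $\mathcal O_2$ commuting with $N$. By Lemma 1 it suffices to find an isometry $v\in Q(B)$ with $\Phi(q(a))v=vq(a)$. The isometry in the opposite direction is obtained by treating $\Phi^{-1}$ in the same way and applying $\Phi$.

Let $(a_j)$ be dense in $C$, let $(b_j)$ be dense in $B$, and let $y_j\in M(B)$ lift $\Phi(q(a_j))$. Let $Y_n\in M(B)$ lift $\sum_i\Phi(q(w_{ni}))q(w_{ni})^*$. Then
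$$Y_m^*Y_n-\delta_{mn}z_n\in B,\qquad y_jY_n-Y_na_j\in B.$$
Put $R_n=\sum_iw_{ni}S^{g(n)}w_{ni}^*$. This element commutes with $N$, and $R_n^*R_n=z_n$. Choose $g(n)$ so large that, for $m,j\le n$,
$$\|(Y_m^*Y_n-\delta_{mn}z_n)R_n\|\le4^{-n},\quad \|(y_jY_n-Y_na_j)R_n\|\le2^{-n},\quad \|b_jY_nR_n\|\le2^{-n}.$$

Set $V_n=Y_nR_n=V_nz_n$. The elements $V_m^*V_n-\delta_{mn}z_n$ belong to $B$ and their norms have a finite double sum. Hence the finite sums of the $V_n$ are uniformly bounded. The series $\sum V_nb$ converges for $b\in B$ because $\sum z_n=1$ strictly, and $\sum bV_n$ converges by the third estimate.

Thus $V=\sum V_n$ exists in $M(B)$, and $V^*V-1\in B$. By the second estimate $y_jV-Va_j\in B$ for all $j$. Take $v=q(V)$. $\square$

For a $C^*$-algebra $D$ write $D_\infty=\ell^\infty(D)/c_0(D)$, and identify $D$ with the constant sequences. We abbreviate
$$\mathcal M_A=M(A)_\infty,\qquad \mathcal J_A=A_\infty,$$
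so that $\mathcal M_A/\mathcal J_A=Q(A)_\infty$. The maps $q,\pi,\Phi$ act on sequences coordinatewise.

Let $C_0\subset N$ be the $C^*$-algebra generated by $\sigma(\Gamma)$ and all the matrix units. Let $D_B$ be the commutant of $q(C_0)$ in $Q(B)$, and define $D_A$ likewise. We include a proof of the next lemma in the form that we need (cf. [F 2], §2 and [F-S], §4).

**Lemma 3.** *The formula*
$$\varepsilon(q(T))=\Big(\frac1{d_n}\sum_iw_{ni}^*Tw_{ni}\Big)_n$$
*defines a unital $*$-homomorphism $\varepsilon:D_B\to\mathcal M_B$, and $\varepsilon(q\nu(x))$ is the class of $x$.*

**Proof.** Since $\|bz_n\|\to0$ for $b\in B$, the map is well defined. Only multiplicativity needs proof.

Let $\xi_n$ be the column with entries $d_n^{-1/2}w_{ni}$. Then $\xi_n^*\xi_n=1$, and the $n$-th term of the sequence above is $\xi_n^*(T\otimes1)\xi_n$. The range projection of $\xi_n$ is the flat projection
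$$\xi_n\xi_n^*=\frac1{d_n}\sum_{i,j}w_{ni}w_{nj}^*\otimes e_{ij}.$$
By Schur's lemma, this is the projection onto the invariant vectors of $U_n=\sigma\otimes\overline{\sigma_n}$.

Let $\delta>0$. Approximating the Kazhdan projection in $C^*(\Gamma)$ (see [Br-O], Ch. 17), we find a finitely supported function $f$ on $\Gamma$ such that
$$\sum_\gamma f(\gamma)=1,\qquad \Big\|\sum_\gamma f(\gamma)U_n(\gamma)-\xi_n\xi_n^*\Big\|\le\delta\quad\text{for all }n.$$
If $q(T)\in D_B$, then for each $\gamma$
$$\|(U_n(\gamma)-1)(T\otimes1)\xi_n\|\le\|[\sigma(\gamma),T]z_n\|\longrightarrow0.$$
Therefore $\limsup_n\|(1-\xi_n\xi_n^*)(T\otimes1)\xi_n\|\le\delta\|T\|$. As $\delta$ is arbitrary, this limit is zero, and multiplicativity follows. $\square$

The following lemma is known (cf. [G-R]).

**Lemma 4.** *A unitary $u\in Q(B)$ with trivial $K_1$-class lifts to a unitary of $M(B)$.*

**Proof.** Let $T$ lift $u$. For large $g$ we have $\|S^{*g}T^*TS^g-1\|<1$, so $uq(S^g)$ lifts to an isometry $V$. The complements of the range projections of $Vt_1$ and $S^gt_1$ majorize copies of $1$. By Kasparov's stabilization theorem both are equivalent to $1$. Hence some unitary $W\in M(B)$ satisfies $WVt_1=S^gt_1$.

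Now $q(W)u$ commutes with the range projection of $q(S^gt_1)$. By (K2) it is homotopic to $1$, so it has a unitary lifting. $\square$

Define
$$\iota(\Phi)=\Big[\sum_{i=1}^2\Phi(q(t_i))q(t_i)^*\Big]\in K_1(Q(B)).$$
For a unitary $u\in Q(B)$, the unitary $\sum q(t_i)uq(t_i)^*$ has class $2[u]$. This gives
$$\iota(\operatorname{Ad}u\circ\Phi)=\iota(\Phi)-[u].\tag{1}$$
We call $\Phi$ *normalized* if $\iota(\Phi)=0$. By (1), an inner perturbation makes any isomorphism normalized. Since $\iota(\Phi^{-1})=-\Phi^{-1}_*\iota(\Phi)$, the inverse of a normalized isomorphism is normalized.

An *asymptotic lifting* of $\Phi$ is a unital $*$-homomorphism $\beta:\mathcal M_A\to\mathcal M_B$ such that

**(L1)** $q\circ\beta=\Phi\circ q$;

**(L2)** for every $k\in\mathcal J_B$ there is $e\in\mathcal J_A$ with $k\beta(e)=k$.

The identity is an asymptotic lifting of the identity. A composition of asymptotic liftings is an asymptotic lifting of the composition.

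For a sequence $g=(g(n))$ of positive integers, let $S^g$ and $P_g$ denote the classes of $(S^{g(n)})$ and $(P_{g(n)})$. Given $e\in\mathcal J_A$, we have $eS^g=0$ for all pointwise sufficiently large $g$. Applying (L2) to a strictly positive element, we obtain:

**(L2′)** if $Y\subset\mathcal J_B$ is separable, then for all pointwise sufficiently large $g$ we have $y\beta(S^g)=0$, that is $y\beta(P_g)=y$, for every $y\in Y$.

**Theorem 1** (on the existence of asymptotic liftings). *Every normalized isomorphism $\Phi$ has an asymptotic lifting $\beta$ which fixes the characteristic sequence $1_Z$ of every $Z\subset\mathbb N$.*

**Proof.** By Lemma 2, some $\Phi_0=\operatorname{Ad}u_0\circ\Phi$ satisfies $\Phi_0(q(a))=q(a)$ for $a\in C_0$. Then $\Phi_0(D_A)=D_B$, and
$$\beta_0=\varepsilon\circ\Phi_0\circ q\circ\nu:\ell^\infty(M(A))\to\mathcal M_B$$
is a unital $*$-homomorphism. It vanishes on finitely supported sequences, because $\varepsilon(q(z_n))=0$. So we may regard it as defined on $\mathcal M_A$.

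(a) *$\beta_0$ fixes $1_Z$.* The projection $\nu(1_Z)$ belongs to $N$. By Lemma 2, a unitary $u$ implements $\Phi_0$ on $C^*(C_0,\nu(1_Z))$. Necessarily $u\in D_B$. Since $1_Z$ is central,
$$\beta_0(1_Z)=\varepsilon(u)1_Z\varepsilon(u)^*=1_Z.$$

(b) *$\beta_0$ satisfies (L2).* Let $k\in\ell^\infty(B)$, and let $y\in M(A)$ lift $\Phi_0^{-1}(q\nu(k))$. From $\nu(k)z_n\in B$ we get $yz_n\in A$, hence $yw_{ni}\in A$. Choose positive contractions $e_n\in A$ with
$$\sum_i\|yw_{ni}(1-e_n)\|\le2^{-n}.$$
Then $y(1-\nu(e))\in A$. Applying $\varepsilon\circ\Phi_0\circ q$ gives $k(1-\beta_0(e))=0$.

(c) *We correct $\beta_0$ so that (L1) holds.* Since $\Phi_0$ fixes the matrix units, $v_n=q(w_{n1})^*\Phi_0(q(w_{n1}))$ is unitary, and
$$\Phi_0(q(w_{ni}))=q(w_{ni})v_n,\qquad 1\le i\le d_n.$$
Put $u_n=v_nu_0$. If $T$ lifts $\Phi_0(q\nu(x))$, it follows that
$$q(w_{ni}^*Tw_{ni})=u_n\Phi(q(x_n))u_n^*.$$
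Thus $\beta_0(x)$ has a representing sequence whose $n$-th term lifts $u_n\Phi(q(x_n))u_n^*$.

The element $\sum_i\beta_0(t_i)t_i^*$ is unitary in $\mathcal M_B$, so its representing terms are eventually invertible. Since $K_1(M(B))=0$, we obtain $\iota(\operatorname{Ad}u_n\circ\Phi)=0$ for large $n$. By (1), $[u_n]=0$ for these $n$.

Lemma 4 gives unitary liftings $W_n$ of these $u_n$, which define a unitary $W\in\mathcal M_B$. Then $\beta=\operatorname{Ad}W^*\circ\beta_0$ satisfies (L1) and keeps the properties (a) and (b). $\square$

For a strictly increasing $\eta:\mathbb N\to\mathbb N$ put $\eta^*(x)=(x_{\eta(n)})_n$. Let $\eta_*(x)$ be the sequence with $x_n$ in position $\eta(n)$ and zero elsewhere. With $\beta$ as in Theorem 1, set $\beta^\eta=\eta^*\circ\beta\circ\eta_*$. Since $\eta_*\eta^*$ is multiplication by $1_{\eta(\mathbb N)}$, we have
$$\beta^\eta\circ\eta^*=\eta^*\circ\beta.\tag{2}$$
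The map $\eta^*$ is surjective on the sequence algebras and on their ideals. So (2) shows that *$\beta^\eta$ is again an asymptotic lifting of $\Phi$*. On constant sequences it equals $\eta^*\circ\beta$.

## 2 Semisplit Extensions and K-homology

For $*$-homomorphisms with values in $\mathcal M_B$, we write $\varphi\approx\psi$ if they are conjugate by a unitary belonging to $1+\mathcal J_B$.

**Lemma 5.** *Let $\varphi,\psi$ be asymptotic liftings of the same isomorphism, and let $E\subset\mathcal M_A$ be a separable unital $C^*$-subalgebra. Then $\varphi\pi|_E\approx\psi\pi|_E$.*

**Proof.** (a) We first obtain conjugacy by some unitary of $\mathcal M_B$. By (L1), the differences $\psi\pi(x)-\varphi\pi(x)$, $x\in E$, lie in $\mathcal J_B$. By (L2′) there is $g$ such that
$$\psi\pi(x)\varphi(S^g)=\varphi\pi(x)\varphi(S^g)=\varphi(S^g)\varphi\pi(x),\qquad x\in E.$$
The same holds with $\varphi$ and $\psi$ interchanged. Lemma 1 applies, the copies of $\mathcal O_2$ being generated by the $\varphi(t_i)$ and by the $\psi(t_i)$.

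(b) For a separable $C^*$-subalgebra $X\subset\mathcal M_B$, the map
$$q:X'\cap\mathcal M_B\to q(X)'\cap Q(B)_\infty$$
is surjective (cf. [K]). Indeed, suppose $[y,X]\subset\mathcal J_B$. Choosing in each coordinate a sufficiently late member of a quasi-central approximate unit of $B$, we find $e\in\mathcal J_B\cap X'$ with $(1-e)[y,X]=0$. Then $(1-e)y$ commutes with $X$ and has image $q(y)$.

(c) Apply (a) to $E_1=C^*(\pi(E),t_1,t_2)$. We get a unitary $U$ with $\psi\pi=\operatorname{Ad}U\circ\varphi\pi$ on $E_1$. Put $X=\varphi\pi\pi(E)$.

By (L1), $q(U)$ belongs to $q(X)'\cap Q(B)_\infty$. It commutes with the isometries $q\varphi\pi(t_i)$, which generate a unital copy of $\mathcal O_2$ in this commutant. Its $K_1$-class there is therefore equal to twice itself, hence zero. By (K2) and (b), $q(U)$ lifts to a unitary $U_0\in X'\cap\mathcal M_B$. So $U_1=UU_0^*\in1+\mathcal J_B$ conjugates $\varphi\pi\pi|_E$ to $\psi\pi\pi|_E$.

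Finally, choose a bijection $b:\mathbb N^2\to\mathbb N$. The unitary $W=\sum s_ks_ls_{b(k,l)}^*$ satisfies $\pi\pi=\operatorname{Ad}W\circ\pi$. Thus $\psi(W)^*U_1\varphi(W)\in1+\mathcal J_B$ conjugates $\varphi\pi|_E$ to $\psi\pi|_E$. $\square$

A $*$-homomorphism $\tau:C\to Q(A)$ is *split* if it lifts to a $*$-homomorphism into $M(A)$, and *semisplit* if it lifts to a completely positive contraction. For separable $C$, the group $KK^1(C,A)$ consists of the semisplit homomorphisms, modulo unitary equivalence and addition of split ones (see [Bl], §§15 and 17.6). Conjugation by a unitary $u\in Q(A)$ does not change the class, since $u\oplus u^*$ lifts.

**Theorem 2** (on the invariance of semisplit extensions). *Let $A,B$ be separable stable $C^*$-algebras and let $\Phi:Q(A)\to Q(B)$ be an isomorphism. Then:*

(i) *$\Phi\circ q$ has a completely positive contractive lifting on every separable $C^*$-subalgebra of $M(A)$;*

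(ii) *there is an invertible $\kappa\in KK(A,B)$ such that, for every separable $C$ and every semisplit $\tau:C\to Q(A)$, the map $\Phi\circ\tau$ is semisplit and*
$$[\Phi\circ\tau]=[\tau]\otimes_A\kappa.$$

**Proof.** We may assume that $\Phi$ is normalized. Let $\beta$ be as in Theorem 1.

(i) Let $E\subset M(A)$ be separable and unital. Lemma 5, applied to $\beta$ and $\beta^\eta$, gives $\beta\pi|_E\approx\eta^*\beta\pi|_E$ for every $\eta$. By the Proposition in the Appendix there is a $*$-homomorphism $\rho:E\to M(B)$ with $\rho\approx\beta\pi|_E$. In particular $q\rho=\Phi q\pi$ on $E$.

Let $y$ be a contraction lifting $\Phi(q(s_1))$. Since $x=s_1^*\pi(x)s_1$, the map $x\mapsto y^*\rho(x)y$ is the required lifting.

(ii) By (i), $\Phi\circ\tau$ is semisplit. Composition with $\Phi$ respects direct sums and unitary equivalence, up to conjugation in $Q(B)$.

If $\tau=q\tau_0$ is split, then $\tau\oplus q\pi\tau_0$ is unitarily equivalent to $q\pi\tau_0$. Applying $\Phi$ and cancelling in the group $KK^1(C,B)$, we get $[\Phi\circ\tau]=0$. Hence there are well defined homomorphisms
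$$\Phi_C:KK^1(C,A)\to KK^1(C,B).$$
They are natural with respect to $*$-homomorphisms in the variable $C$, and $\Phi^{-1}$ provides their inverses.

In Cuntz's picture ([Bl], 17.8), every $KK$-element is a product of classes of $*$-homomorphisms and of inverses of such classes. So the maps $\Phi_C$ commute with Kasparov products on the left.

Let $C_1=C_0(\mathbb R)\otimes A$, let $\theta\in KK^1(C_1,A)$ be the invertible Bott element, and put $\kappa=\theta^{-1}\otimes\Phi_{C_1}(\theta)$. Then
$$\Phi_C(x)=\Phi_C\big((x\otimes\theta^{-1})\otimes\theta\big)=x\otimes\kappa.$$
The element obtained in the same way from $\Phi^{-1}$ is inverse to $\kappa$. $\square$

**Theorem 3** (on automorphisms of the Calkin algebra). *Let $\Phi$ be an automorphism of $Q(\mathcal K)$. Then:*

(i) *$\Phi$ acts trivially on $KK^1(C,\mathbb C)$ for every separable $C^*$-algebra $C$;*

(ii) *if $X\subset Q(\mathcal K)$ is a separable unital $C^*$-subalgebra whose inclusion is semisplit, then $\Phi$ is implemented on $X$ by a unitary.*

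**Proof.** The element $\kappa$ of Theorem 2 is invertible in $KK(\mathcal K,\mathcal K)=\mathbb Z$. Applied to the Toeplitz extension, that theorem shows that $\Phi$ multiplies the index of the shift by $\kappa$. Every automorphism of the Calkin algebra preserves the Fredholm index ([Ind], Theorem A). Hence $\kappa=1$, which proves (i).

Let $\tau$ be the inclusion of $X$. By (i) there is a representation $\rho$ of $X$ such that $\tau\oplus q\rho$ and $\Phi\tau\oplus q\rho$ are unitarily equivalent. Cutting down by the images of the unit and adding a further representation, we may take $\rho$ unital and infinite dimensional.

Both $\tau$ and $\Phi\tau$ are unital and injective, so both absorb $q\rho$ by Voiculescu's theorem (see [Ar]). They are therefore unitarily equivalent. $\square$

For instance, (ii) applies to the image of any separable unital $C^*$-algebra of operators containing no non-zero compact operator, such as the reduced $C^*$-algebra of a free group on two generators.

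## 3 Local Lifting for $\mathcal O_\infty$-stable Algebras

A $C^*$-algebra is *separably $\mathcal O_\infty$-stable* if each of its separable subalgebras lies in a separable $\mathcal O_\infty$-stable one. By [F-S], Theorem B, for separable stable $A$ this property holds for all or for none of $A$, $M(A)$, $Q(A)$.

Assume in this section that $A$ is $\mathcal O_\infty$-stable. Since $Q(A)\cong Q(B)$, both $M(A)$ and $M(B)$ are separably $\mathcal O_\infty$-stable. So both have the following property:

**(∗)** given a finite subset $F$, an integer $m$ and $\delta>0$, there are $m$ isometries with mutually orthogonal ranges which commute with $F$ to within $\delta$.

This allows us to remove $\pi$ from Lemma 5.

**Lemma 6.** *Let $\varphi,\psi$ be asymptotic liftings of the same isomorphism. Then $\varphi|_E\approx\psi|_E$ for every separable unital $C^*$-subalgebra $E\subset\mathcal M_A$.*

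**Proof.** (a) For every sequence $g$ we have
$$P_g\precsim P_1\quad\text{in }\pi(E)'\cap\mathcal M_A.\tag{3}$$
To see this, let the sequences $(x^{(j)}_n)_n$, $j\ge1$, represent a dense subset of $E$. By (∗) choose isometries $r_{nl}\in M(A)$, $l\le g(n)$, with orthogonal ranges for each fixed $n$, such that
$$\|[r_{nl},x_n^{(j)}]\|\le\frac1{n\,g(n)},\qquad j\le n.$$
Then $T=\big(\sum_{l\le g(n)}s_1r_{nl}s_l^*\big)_n$ commutes with $\pi(E)$, and $T^*T=P_g$, $TT^*\le P_1$. Taking $g=2$, we also see that $P_1$ is properly infinite in this commutant.

(b) By Lemma 5 we may assume that $\varphi\pi=\psi\pi$ on $E$. Denote this common restriction by $\Lambda$, and put
$$D=\Lambda(E)'\cap\mathcal M_B,\qquad p=\varphi(P_1),\qquad p'=\psi(P_1).$$
Both $\varphi$ and $\psi$ map $\pi(E)'\cap\mathcal M_A$ into $D$. The element $y_0=\psi(S)\varphi(S)^*\in D$ is a partial isometry from $1-p$ to $1-p'$, and
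$$k=y_0-(1-p)\in\mathcal J_B.$$
By (L2′) choose $g$ such that $R=\varphi(P_g)$ satisfies $Rk=kR=k$. Since $R\ge p$, we have $y_0(1-R)=(1-R)y_0=1-R$. Hence $R\ge p'$, and $y=y_0-(1-R)$ satisfies
$$y^*y=R-p,\qquad yy^*=R-p',\qquad q(y)=q(R-p).\tag{4}$$

By (3), $R\precsim p$ in $D$. Next, $R-\psi(P_g)\in\mathcal J_B$, so (L2′) gives $g'\ge g$ such that $\psi(P_{g'})$ is a right unit for this difference. Then $R\le\psi(P_{g'})\precsim p'$. Thus $p$ and $p'$ are full and properly infinite in $RDR$.

(c) By (4), $p$ and $p'$ have the same class in $K_0(RDR)$. By (K1) there is $w\in D$ with $w^*w=p$ and $ww^*=p'$. Then $w+y$ is a unitary of $RDR$. By (K1) again, after multiplying $w$ on the right by a unitary of $pDp$, we may assume that $[w+y]=0$ in $K_1(RDR)$.

Since $q(p)=q(p')$, the element $q(w)$ is a unitary of $q(pDp)$, and
$$q(w+y)=q(w)+q(R-p).$$
The algebra $q(pDp)$ is a full corner of $q(RDR)$. Hence $[q(w)]=0$ in $K_1(q(pDp))$.

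By (∗), there are isometries $r_1,r_2\in\mathcal M_B$ with orthogonal ranges which commute with $C^*(\Lambda(E),w)$. Apply (K2) in $q(pDp)$ with the projection $q(r_1r_1^*p)$. It shows that $q(w)$ is homotopic to the unit, so $q(w)$ lifts to a unitary $c\in pDp$. Replacing $w$ by $wc^*$, we have $q(w)=q(p)$.

Now $u=\psi(s_1)^*w\varphi(s_1)$ is a unitary in $1+\mathcal J_B$. For $x\in E$,
$$u\varphi(x)=\psi(s_1)^*w\Lambda(x)\varphi(s_1)=\psi(s_1)^*\Lambda(x)w\varphi(s_1)=\psi(x)u.\qquad\square$$

**Theorem 4** (on the local lifting of corona isomorphisms). *Let $A,B$ be separable stable $C^*$-algebras, with $A\cong A\otimes\mathcal O_\infty$, and let $\Phi:Q(A)\to Q(B)$ be an isomorphism. There is a unitary $u\in Q(B)$ with the following property: for every separable $C^*$-subalgebra $X\subset Q(A)$ there is an isomorphism $\alpha:A\to B$ such that*
$$\Phi(x)=u\,\bar\alpha(x)\,u^*,\qquad x\in X.$$

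**Proof.** We may assume that $\Phi$ is normalized and $X$ is unital; we prove the statement with $u=1$. The algebras
$$E=q^{-1}(X)\subset M(A),\qquad F=q^{-1}(\Phi(X))\subset M(B)$$
are separable. Let $\beta$ and $\beta'$ be the asymptotic liftings of $\Phi$ and $\Phi^{-1}$ given by Theorem 1.

Lemma 6, applied to $\beta$ and $\beta^\eta$, gives $\beta|_E\approx\eta^*\beta|_E$ for all $\eta$. By the Proposition in the Appendix there are a unital $*$-homomorphism $\alpha_1:E\to M(B)$ and a unitary $U\in1+\mathcal J_B$ such that
$$\beta|_E=\operatorname{Ad}U\circ\alpha_1.$$
Then $q\alpha_1=\Phi q$, so $\alpha_1(E)\subset F$ and $\alpha_1(A)\subset B$. In the same way $\beta'|_F=\operatorname{Ad}U'\circ\alpha_2$, where $U'\in1+\mathcal J_A$ and $\alpha_2:F\to E$ maps $B$ into $A$.

On $E$ we have
$$\beta'\beta=\operatorname{Ad}\big(\beta'(U)U'\big)\circ\alpha_2\alpha_1,\qquad \beta'(U)U'\in1+\mathcal J_A.$$
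Both $\beta'\beta$ and the identity are asymptotic liftings of the identity of $Q(A)$. By Lemma 6, $\alpha_2\alpha_1\approx\operatorname{id}_E$. This means that $\alpha_2\alpha_1$ is a pointwise norm limit of conjugations by unitaries of $1+A$. Symmetrically, $\alpha_1\alpha_2$ is such a limit with unitaries of $1+B$.

The Corollary in the Appendix gives an isomorphism $\alpha:E\to F$ with $q\alpha=q\alpha_1=\Phi q$. It maps $A$ onto $B$. Since $B$ is an essential ideal of $F$, the map $\alpha$ agrees on $E$ with the multiplier extension of $\alpha|_A$. Thus $\alpha|_A$ induces $\Phi$ on $X$. $\square$

A separable simple non-unital $\mathcal O_\infty$-stable algebra is purely infinite, and so it is stable by Zhang's dichotomy (see [R], 4.1). Hence Sakai's question has the following answer.

**Corollary 1.** *Two separable, simple, non-unital, $\mathcal O_\infty$-stable $C^*$-algebras are isomorphic if and only if their corona algebras are isomorphic.* $\square$

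For the Cuntz algebra $\mathcal O_2$, local triviality becomes local innerness.

**Corollary 2.** *Every automorphism of $Q(\mathcal O_2\otimes\mathcal K)$ is implemented by a unitary on each separable $C^*$-subalgebra.*

**Proof.** Let $A=\mathcal O_2\otimes\mathcal K$. By Theorem 4 it suffices to treat $\bar\alpha$, for an automorphism $\alpha$ of $A$. Such an $\alpha$ is approximately inner (see [R], Ch. 8).

Let $(x_j)$ be dense in a separable unital $C^*$-subalgebra $E\subset M(A)$. Write $y_n\simeq y_n'$ when $\sum\|y_n-y_n'\|<\infty$. A quasi-central approximate unit provides positive $f_n\in A$ such that
$$\sum f_n^2=1\ \text{strictly},\qquad f_nf_m=0\ \text{ for }|n-m|>1,\qquad [f_n,x_j]\simeq0\ \text{ for each }j.$$
Put $G_n=\{f_n,x_1f_n,\dots,x_nf_n\}$, and choose unitaries $u_n\in M(A)$ implementing $\alpha$ on $G_n$ to within $2^{-n}$.

Starting with $b_0=1$, use (∗) to choose isometries $a_n,b_n$ with orthogonal ranges which commute to within $2^{-n}$ with
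$$G_n\cup G_{n+1}\cup\{b_{n-1}^*u_n^*u_{n+1}\}.$$
The isometries $r_n=u_nb_{n-1}a_n$ satisfy $r_n^*r_{n+1}\simeq0$. Put $T_n=\alpha(f_n)r_n\in A$. Then $T_n\simeq r_nf_n$, and $T_n^*T_m=0$ for $|n-m|>1$. Moreover,
$$T_n^*T_n\simeq f_n^2,\qquad T_n^*T_{n+1}\simeq0,\qquad \alpha(x_j)T_n-T_nx_j\simeq r_n[x_j,f_n]\simeq0.$$
Hence $T=\sum T_n$ converges strictly, $T^*T-1\in A$, and $\alpha(x)T-Tx\in A$ for $x\in E$.

The same construction for $\alpha^{-1}$ and $\alpha(E)$ gives an isometry of $Q(A)$ intertwining in the opposite direction. Every separable subalgebra of $Q(A)$ commutes with a unital copy of $\mathcal O_2$ ([F-S], Theorem A). Lemma 1 completes the proof. $\square$

The hypothesis of $\mathcal O_\infty$-stability enters Theorem 4 only through Lemma 6, chiefly through the comparison (3) for unbounded $g$. We have no substitute for (3) when $A=\mathcal K$. This is why Theorem 3 is restricted to semisplit extensions, and why Sakai's question is not answered here for general simple algebras.

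## Appendix

Two standard intertwining arguments were used above, with the extra requirement that the unitaries be scalar modulo the ideal. The first is intertwining through reparametrization (see [G], §4).

**Proposition.** *Let $E$ be a separable unital $C^*$-algebra, and let $\varphi:E\to\mathcal M_B$ be a unital $*$-homomorphism with $\varphi\approx\eta^*\varphi$ for every strictly increasing $\eta$. Then $\varphi\approx\alpha$ for some unital $*$-homomorphism $\alpha:E\to M(B)$.*

**Proof.** Choose maps $\varphi_n:E\to M(B)$ representing $\varphi$, and increasing finite sets $E_k$ with dense union in $E$. By polar decomposition, each unitary of $1+\mathcal J_B$ is represented by a sequence of unitaries of $1+B$.

For each $k$ there is $n_k$ such that, whenever $m,n\ge n_k$, some unitary $u\in1+B$ satisfies
$$\|u\varphi_m(x)u^*-\varphi_n(x)\|\le2^{-k},\qquad x\in E_k.$$
Otherwise the exceptional pairs would give strictly increasing $\eta_1,\eta_2$ with $\eta_1^*\varphi\not\approx\eta_2^*\varphi$.

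Take the $n_k$ strictly increasing. Choose recursively unitaries $v_k\in1+B$ so that the maps $\alpha_k=\operatorname{Ad}v_k\circ\varphi_{n_k}$ satisfy $\|\alpha_{k+1}(x)-\alpha_k(x)\|\le2^{-k}$ on $E_k$. Since
$$\limsup_k\|\alpha_k(x)-\alpha_k(y)\|\le\|x-y\|,$$
they converge pointwise on all of $E$. The limit $\alpha$ is a unital $*$-homomorphism.

For $n_k\le n<n_{k+1}$, the map $\varphi_n$ is within $3\cdot2^{-k}$ on $E_k$ of a conjugate of $\alpha$ by a unitary of $1+B$. Hence $\varphi\approx\alpha$. $\square$

The second is Elliott's two-sided intertwining (see [R], 2.3).

**Corollary** (of Elliott's argument). *Let $A\subset E\subset M(A)$ and $B\subset F\subset M(B)$, with $E,F$ separable unital $C^*$-subalgebras. Let $\alpha_1:E\to F$ and $\alpha_2:F\to E$ be unital $*$-homomorphisms with $\alpha_1(A)\subset B$ and $\alpha_2(B)\subset A$. Assume that $\alpha_2\alpha_1$ and $\alpha_1\alpha_2$ are pointwise norm limits of conjugations by unitaries of $1+A$ and of $1+B$, respectively. Then there is an isomorphism $\alpha:E\to F$ with $q\alpha=q\alpha_1$.*

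**Proof.** The hypotheses persist when $\alpha_1$ is conjugated by a unitary of $1+B$, or $\alpha_2$ by one of $1+A$. We can therefore choose alternately such conjugates $\varphi_k$ of $\alpha_1$ and $\psi_k$ of $\alpha_2$, together with increasing finite sets $E_k$ and $F_k$ with dense unions, so that
$$\varphi_k(E_k)\subset F_k,\qquad\psi_k(F_k)\subset E_{k+1},$$
$$\|\psi_k\varphi_k(x)-x\|\le2^{-k}\ \ (x\in E_k),\qquad \|\varphi_{k+1}\psi_k(y)-y\|\le2^{-k}\ \ (y\in F_k).$$
The sequences $(\varphi_k)$ and $(\psi_k)$ converge pointwise to mutually inverse $*$-homomorphisms. Since $q\varphi_k=q\alpha_1$ for all $k$, the limit of the $\varphi_k$ is as required. $\square$
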